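\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Card}{\operatorname{Card}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}

\title[Complexity in two integer bases]{On the complexity of the expansions of real numbers in two integer bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $r,s\ge2$ be multiplicatively independent integers and let $\xi$ be an irrational real number which is not a Liouville number. We prove that, for every $\eta<1/6$, the numbers of blocks of length $n$ in the $r$-ary and in the $s$-ary expansion of $\xi$ add up to more than $n(\log n)^\eta$ for infinitely many $n$. The proof is effective and does not use the Subspace Theorem.
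\end{abstract}

\maketitle

\section{Introduction}

Let $b\ge2$ be an integer and let $x_1x_2\ldots$ be the sequence of $b$-ary digits of the fractional part of a real number $\xi$. The block complexity of $\xi$ in base $b$ is the function
$$
p(n,\xi,b)=\Card\{x_{j+1}\ldots x_{j+n}: j\ge0\},\qquad n\ge 1 .
$$
It is bounded when $\xi$ is rational. Otherwise it is at least $n+1$, by a theorem of Morse and Hedlund \cite{MH}, and the Sturmian words attain this bound.

An irrational number should not have low complexity in two multiplicatively independent bases $r$ and $s$. A conjecture of Furstenberg \cite{Fu} predicts that
$$
\lim_{n\to+\infty}\Bigl(\frac{\log p(n,\xi,r)}{n\log r}+\frac{\log p(n,\xi,s)}{n\log s}\Bigr)\ge1 .
$$
Shmerkin \cite{Sh} and Wu \cite{Wu} proved that the exceptions form a set of Hausdorff dimension zero. Hochman \cite{Ho} confirmed the conjecture for almost every point of a non-atomic $\times r$-invariant measure of zero entropy. Much less is known about individual numbers. Bugeaud \cite{Bu} showed that the two expansions cannot both have very few non-zero digits. Bugeaud and Kim \cite{BK} proved that every irrational $\xi$ satisfies
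\begin{equation}\label{eqBK}
\lim_{n\to+\infty}\bigl(p(n,\xi,r)+p(n,\xi,s)-2n\bigr)=+\infty .
\end{equation}
Adamczewski and Faverjon \cite{AF} proved that the two expansions cannot both be automatic. These last two results concern particular words of complexity $O(n)$. Our main result gains a power of $\log n$ over that order of growth.

\begin{theorem}\label{main}
Let $r,s\ge2$ be multiplicatively independent integers and let $\xi$ be an irrational real number which is not a Liouville number. For every $\eta<1/6$ we have
$$
\limsup_{n\to+\infty}\frac{p(n,\xi,r)+p(n,\xi,s)}{n(\log n)^{\eta}}=+\infty .
$$
\end{theorem}

Estimates of this shape are known for a single expansion of an algebraic irrational number, with $\eta<1/11$ by Bugeaud and Evertse \cite{BE} and with $\eta<1/2$ by Stephan \cite{St}. Theorem \ref{main} follows from a statement which is uniform in $\xi$ and locates the values of $n$.

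\begin{theorem}\label{finite}
Let $r,s\ge2$ be multiplicatively independent integers and let $\eta,\theta>0$ satisfy $2\eta+\theta<1/3$. There is an effectively computable $N_0=N_0(r,s,\eta,\theta)$ such that, for every integer $N\ge N_0$ and every irrational real number $\xi$, at least one of the following holds.

{\rm(1)} Some integer $n$ with $N\le n\le N\exp((\log N)^{1/3})$ satisfies
$$
p(n,\xi,r)+p(n,\xi,s)>n(\log n)^\eta .
$$

{\rm(2)} Some rational number $p/q$ with $1\le q\le\exp(N^2)$ satisfies
$$
|\xi-p/q|\le e^{-N}q^{-\exp((\log N)^\theta)} .
$$
\end{theorem}

Theorem \ref{finite} also applies to many Liouville numbers, but we obtain no explicit rate for all of them. To cover the remaining ones, we record what our method gives when it is combined with the Subspace Theorem.

\begin{theorem}\label{all}
For $r,s$ as above and every irrational real number $\xi$, the sequence $(p(n,\xi,r)+p(n,\xi,s))/n$ is unbounded.
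\end{theorem}

This contains \eqref{eqBK}, since the sequence in \eqref{eqBK} is non-decreasing. All these bounds remain far from Furstenberg's conjecture.

The proof of Theorem \ref{finite} runs as follows. A number of low complexity in base $b$ is the sum of a sparse series in $1/b$ with few distinct coefficients. At each scale where $\xi$ has no exceptionally good algebraic approximation, a counting argument turns the equality of the two series into an exact relation. Enough such relations allow us to eliminate the coefficients, which leaves a vanishing sum of numbers $r^{-t}s^{-u}$ with small integer coefficients. We then construct derivations to show that such sums cannot exist at two suitably separated scales. The same derivations rule out irrational algebraic approximations.

Several ideas are borrowed. The last part of Lemma \ref{sparse} adapts the analysis of block trees by Kociumaka, Navarro and Prezza \cite{KNP}. The choice of a degree at which a space of polynomials almost stops growing is familiar from the theory of moving targets \cite{RV}. Our use of derivations is modelled on function field arguments of Kolchin \cite{Ko} and of Brownawell and Masser \cite{BM}; Wronskians were used to bound heights by Amoroso, Masser and Zannier \cite{AMZ}. The proof of Theorem \ref{all} chooses bases adapted to the places, in the manner of Corvaja and Zannier \cite{CZ}.

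Section 2 contains auxiliary results. The relations are constructed in Section 3 and the derivations in Section 4. Section 5 deals with algebraic approximations, and the theorems are proved in Section 6.

\section{Auxiliary results}

We fix $r$ and $s$, put $B=2rs$, and assume that $\xi$ is irrational with $0<\xi<1$. Unless otherwise stated, implied constants and the meaning of `large' depend only on $r,s$ and are effective. We write $h$ for the absolute logarithmic Weil height. Since $r$ and $s$ are multiplicatively independent,
\begin{equation}\label{indep}
h(r^ts^u)\gg|t|+|u|\qquad(t,u\in\Z).
\end{equation}

\begin{lemma}\label{sparse}
Let $b\in\{r,s\}$ and let $d,N,S\ge2$ be integers such that $p(n,\xi,b)\le dn$ for $N\le n\le2^{S+2}N$. Then $\xi=\sum_{t\ge0}A_tb^{-t}$, where:

{\rm(1)} the $A_t$ are rational numbers in $[-1,1]$ of height $O(dN)$, and they take at most $2d+1$ non-zero values;

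{\rm(2)} there are $O(d2^S)$ indices $t<2^SN$ with $A_t\ne0$;

{\rm(3)} there is a set $\Sigma$ of $O(dS+d^2)$ integers in $[0,2^SN]$ such that each of these indices is a sum of $S$ elements of $\Sigma$.
\end{lemma}

\begin{proof}
Write $p(n)=p(n,\xi,b)$ and choose $n\in[N,2N)$ with $p(n+1)-p(n)\le2d$. Let $V=v_1\ldots v_n$ be a factor of the expansion $x_1x_2\ldots$. At most one word $Vc$, with $c$ a letter, has a period $\le n/2$. Indeed, if $Vc$ and $Vc'$ have periods $g,g'\le n/2$, then $c=v_{n+1-g-g'}=c'$. Select a factor $Vc$, taking this periodic word whenever it is a factor. Call the factors of length $n+1$ which have not been selected \emph{exceptional}. There are at most $2d$ of them, and two occurrences of the same one are more than $n/2$ apart.

Starting from $V$ and always using the selected extension of the last $n$ letters, we obtain an infinite word whose preperiod and period add up to at most $p(n)$. Let $\rho(V)\in[0,1]$ be the rational number with these digits. Its height is $O(dN)$. Put $V_t=x_{t+1}\ldots x_{t+n}$, $A_0=\rho(V_0)$ and
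$$
A_t=x_t+\rho(V_t)-b\rho(V_{t-1})\qquad(t\ge1).
$$
The series $\sum A_tb^{-t}$ telescopes to $\xi$. Moreover $A_t=\rho(V_t)-\rho(V')$, where $V'$ is the suffix of length $n$ of the selected extension of $V_{t-1}$. Thus $A_t$ depends only on $x_t\ldots x_{t+n}$, and it vanishes unless this factor is exceptional. This proves (1) and (2).

Put $n_j=2^jN$. For $1\le j\le S$, let $U_j$ be the set of positions covered by the leftmost occurrences of the factors of length $m=n_{j+1}$. If such an occurrence starts at $i>m$, then the factors of length $2m$ starting at $i-m+1,\ldots,i$ are leftmost occurrences as well. So any family of such $i$ at mutual distances $\ge m$ has at most $p(2m)/m\le2d$ members. Hence $U_j$ is covered by $O(d)$ intervals of length $n_j$.

Consider an occurrence of an exceptional factor starting at $t<2^SN$. It lies in $(0,n_{S+1}]\subset U_S$. Suppose that it has been moved to an occurrence in $U_{j+1}$, where $j\ge1$. As $n+1\le n_j$, it is contained in an interval $(in_j,(i+2)n_j]$ with $i\ge 0$, and only $O(d)$ such intervals meet $U_{j+1}$. Translating this interval to the leftmost occurrence of the word written on it, we move our occurrence into $U_j$. After $S-1$ translations, each taken from a set of $O(d)$ possibilities, we reach one of the $O(d^2)$ exceptional occurrences in $U_1$. We let $\Sigma$ consist of $0$, the translation lengths used and the final positions.
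\end{proof}

The next lemma is the usual link between repetitions and approximation, as in \cite{AB}.

\begin{lemma}\label{rep}
If $p(2n,\xi,r)\le2dn$, there are integers $u\ge0$, $v$ and $p$ with $u+n\le v\le3dn$ and $|(r^v-r^u)\xi-p|\le r^{-n}$.
\end{lemma}

\begin{proof}
Two positions $u<u'$ in $[0,2dn]$ are followed by the same $2n$ digits. Let $v$ be the least integer $\ge u+n$ which is congruent to $u$ modulo $u'-u$. Then $v<u'+n$, and $u$ and $v$ are followed by the same $n$ digits.
\end{proof}

Unless its variable is named otherwise, a \emph{polynomial} is an element of a ring $\Z[X_1^{\pm1},X_2^{\pm1},\ldots,Y_1,Y_2,\ldots]$ in finitely many variables. It has \emph{level} $l$ if the absolute values of its coefficients add up to at most $2^l$ and, in each monomial, the absolute values of the exponents add up to at most $l$. Thus the level is an upper bound, and levels add under multiplication.

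\begin{lemma}\label{sard}
Let $l\ge R\ge2$ and let $f_1,\ldots,f_\rho,\varphi,\psi$ be polynomials of level $l$ in at most $R$ variables. Let $x$ be an algebraic point at which the $f_i$ vanish and have linearly independent differentials. Assume that $\psi(x)\ne0$ and that the differential of $\varphi/\psi$ at $x$ is a linear combination of those of the $f_i$. Then $h(\varphi(x)/\psi(x))\le l^{O(R)}$.
\end{lemma}

\begin{proof}
We use the following consequence of the arithmetic B\'ezout inequality \cite[Section 2.2]{KPS}. If ordinary polynomials in $m$ variables over $\overline\Q$ have degree at most $\delta\ge2$, and the family of their coefficients has height at most $\delta$, then every isolated common zero has height at most $\delta^{O(m)}$.

Let $\mu$ be a $\rho\times\rho$ minor of the Jacobian matrix of the $f_i$ with $\mu(x)\ne0$. With an extra variable $X_0$, let $\mathcal Z$ be the affine algebraic set defined by the equations $f_i=0$ and $X_0\mu\psi\prod_{i\ge1} X_i=1$, and by the condition that $df_1,\ldots,df_\rho,\psi\,d\varphi-\varphi\,d\psi$ have rank at most $\rho$. After clearing monomial denominators, the equations have degree and height $l^{O(1)}$. Let $\mathcal Z'$ be an irreducible component containing the point above $x$. The differential of $\varphi/\psi$ vanishes on the smooth part of $\mathcal Z'$, so $\varphi/\psi$ is constant on $\mathcal Z'$.

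Choose $\dim\mathcal Z'$ coordinates which are algebraically independent on $\mathcal Z'$. Since tuples of roots of unity are Zariski dense, we can set these coordinates equal to roots of unity in such a way that the resulting section of $\mathcal Z$ has an isolated point $y\in\mathcal Z'$. Then $h(y)\le l^{O(R)}$, and $\varphi/\psi$ takes the same value at $x$ and at $y$.
\end{proof}

\section{Relations with a gap}

A \emph{system} is a family of at most $R$ variables, $R\ge 2$, each with a weight in $\Z^2$ and a rational value. A variable $X_i$ of weight $(t,u)$ has the value $r^{-t}s^{-u}$. A variable $Y_i$ has weight $(0,0)$ and an arbitrary rational value. Weights extend additively to monomials. We write $P(x)$ for the value of a polynomial $P$, and call $P$ a \emph{relation} if $P(x)=0$. A monomial or a system is \emph{pure} if it involves no $Y_i$.

Let $q$ be the product of the denominators of the $Y_i(x)$. The system has \emph{height} $H$ if $H\ge1+\sum h(Y_i(x))$. For $P$ of level $l$ with weights in $[T_0,T]\times[U_0,U]$, we then have
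\begin{equation}\label{liou}
|P(x)|\le e^{lH}r^{-T_0}s^{-U_0},\qquad q^lr^Ts^UP(x)\in\Z,\qquad q\le e^H .
\end{equation}

Let $\cP(l;T,U)$ be the set of polynomials of level $l$ with weights in $[0,T)\times[0,U)$, let $\cV(l;T,U)$ be the set of their values, and put
$$
\nu(l;T,U)=\log\Card\cV(l;T,U).
$$
We omit $U$ when $U=T$. Two simple facts will be used constantly.

\smallskip
\noindent\emph{Covering.} If $[0,T)\times[0,U)$ is covered by rectangles $c_i+[0,T_i)\times[0,U_i)$, where each $c_i$ is the weight of a pure monomial of level $l'$, then $\nu(l;T,U)\le\sum_i\nu(l+l';T_i,U_i)$.

\smallskip
\noindent\emph{Stabilization.} Counting polynomials gives $1\le\nu(l;T,U)\le(3l)^{R+1}$ for $l,T,U\ge1$. Hence, given $\eps>0$, $\lambda\ge1$ and any sequences $(T_i)$, $(U_i)$ of positive integers, some positive integer $i\ll_\eps R\log(R\lambda)$ satisfies
$$
\nu((i+1)\lambda;T_{i+1},U_{i+1})\le(1+\eps)\,\nu(i\lambda;T_i,U_i).
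$$

\begin{definition}
A \emph{link} of level $l$, size $\Delta$ and gap $g\ge 1$ is a pair $L,L'\in\cP(l;\Delta)$ with $L(x)=L'(x)\ne0$ such that, in one of the two coordinates, every weight of $L$ exceeds every weight of $L'$ by at least $g$.
\end{definition}

The next two lemmas say that $\nu$ grows like an area if there is no link, and like a length if there is one.

\begin{lemma}\label{pack}
Assume that $(i(T+g),j(T+g))$ is the weight of a pure monomial $m_{ij}$ of level $l'$ for $0\le i<a$, $0\le j<b$, and that $ab\le2^{l'}$. If there is no link of level $l+l'+1$, size $\max(a,b)(T+g)-g$ and gap $g$, then
$$
\nu(l+l';a(T+g)-g,\,b(T+g)-g)\ge ab\,\nu(l;T).
$$
\end{lemma}

\begin{proof}
It is enough to show that the sums $\sum m_{ij}(x)y_{ij}$ with $y_{ij}\in\cV(l;T)$ are distinct. Otherwise there is a relation $\sum m_{ij}P_{ij}$ with $P_{ij}\in\cP(l+1;T)$ and some $P_{ij}(x)\ne0$. If one of the rows $\sum_im_{ij}P_{ij}$ has a non-zero value, the last such row and minus the sum of the preceding rows form a link. If not, the same argument applies to the terms of a single row.
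\end{proof}

\begin{lemma}\label{reduce}
Let $(L,L')$ be a link of level $l_0$, size $\Delta$ and gap $g$ in the second coordinate, and assume that some variable has weight $(0,\Delta)$. For each $j\ge1$ there is a pure monomial $m$ such that, for every $P\in\cP(l;jg)$, the polynomial $mL^jP$ is congruent modulo $L-L'$ to an element of $\cP(l+2jl_0;2j\Delta,3\Delta)$. The symmetric statement holds for the first coordinate.
\end{lemma}

\begin{proof}
Let $u_0$ be the least second weight in $L$. Given a polynomial with second weights in $[u,u+U)$, multiply its terms of second weight $<u+\Delta$ by $L$ and the others by $L'$. Modulo $L-L'$ this is multiplication by $L$. The new second weights lie in
$$
[u+u_0,\ u+u_0+\max(2\Delta,U-g)),
$$
the level increases by $l_0$, and the first weights increase by less than $\Delta$. Do this $j$ times, and divide by the $\lfloor ju_0/\Delta\rfloor$-th power of the variable of weight $(0,\Delta)$.
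\end{proof}

For the rest of this section, let $S\ge d\ge2$ and $N\ge2$, and assume that
\begin{equation}\label{hyp}
p(n,\xi,r)+p(n,\xi,s)\le dn\qquad(N\le n\le2^{S+2}N).
\end{equation}
Apply Lemma \ref{sparse} in both bases, and call the resulting sets $\Sigma_r,\Sigma_s$. The system $\mathfrak S(N)$ has one variable $Y_i$ for each non-zero value of the coefficients of the two series, so at most $4d+2$ of them. Its variables $X_i$ have the weights
$$
(\sigma,0)\ \ (\sigma\in\Sigma_r),\qquad(0,\sigma)\ \ (\sigma\in\Sigma_s),\qquad(2^iN,0),\ (0,2^iN)\ \ (0\le i\le S).
$$
It has height $H\ll d^2N$. Put $R=C_1dS$ with $C_1$ a large integer constant. Then there are at most $R$ variables. The truncated series give polynomials $F,G$ of level $R$, with weights in $[0,2^SN)\times\{0\}$ and $\{0\}\times[0,2^SN)$ respectively, such that
$$
|\xi-F(x)|\le2r^{-2^SN},\qquad|\xi-G(x)|\le2s^{-2^SN}.
$$

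Given an integer $J\ge2$, put $K=20J^2$. We call a positive integer $w$ \emph{good} if $|Q(\xi)|\ge B^{-Kw}$ for every non-zero $Q\in\Z[z]$ of degree $<J$ whose coefficients are at most $B^{2w}$ in absolute value.

\begin{proposition}\label{onelink}
There are an integer $J\ge 2$ and a power $k$ of $2$, depending only on $r,s$, with the following property. If $R$ is large, $w$ is good, $w/N$ is a power of $2$ and $R^9N\le w\le2^SN/k$, then $\mathfrak S(N)$ has a link of level $R^6$, size $kw$ and gap $w$.
\end{proposition}

\begin{proof}
Let $a$ be a large power of $2$, let $k$ be a power of $2$ which is large in terms of $a$, and let $R$ be large in terms of $k$. Put
$$
J=2a^2,\qquad m=k/a,\qquad I=k/a^2,\qquad Z=r^{-aw}.
$$
The constants in $O(1/a)$ below are absolute. All levels will be $o(R^6)$, and $e^{R^6H}\le2^w$. The points $(iw,jw)$ with $0\le i,j\le2k$ are weights of pure monomials of level $4k$.

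Let $P$ have level $l$ and non-negative weights, and let $j<J$. By \eqref{liou}, the number $\xi^jP(x)$ differs by $O(e^{(l+JR)H}r^{-kw})$ from the value of the part of $F^jP$ of first weight $<kw$. The same holds with $G$, $s$ and the second weight.

\smallskip
\emph{Step 1.} By stabilization, there is $l_0\ll R^3\log R$ such that $\nu(l_0+R^2;w)\le\frac32\nu(l_0;w)$. Since $IJ=2k$, there are $\exp(2k\nu(l_0;w))$ families $(y_{ij})_{0\le i<I,\,0\le j<J}$ in $\cV(l_0;w)$. Using $F$, we see that each sum $\sum y_{ij}\xi^jZ^i$ is within $2^wr^{-kw}$ of an element of $\cV(l_0+2JR;kw,w)$. By covering, this set has at most $\exp(\frac32k\nu(l_0;w))$ elements. Subtracting two families, we find $y_{ij}\in\cV(l_0+1;w)$, not all zero, such that
$$
\beta(z)=\sum_{i<I}\Bigl(\sum_{j<J}y_{ij}\xi^j\Bigr)z^i\in\mathbb R[z]
\quad\text{satisfies}\quad|\beta(Z)|\le2^{w+1}r^{-kw}.
$$
The $y_{ij}$ are bounded by $2^w$ and have a common denominator at most $B^w$. As $w$ is good, some coefficient of $\beta$ has absolute value at least $B^{-(K+1)w}$.

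\smallskip
\emph{Step 2.} Assume from now on that the required link does not exist. Choose $l\ll R^5\log R$ with $\nu(l+2R^4;aw)\le(1+1/a)\rho$, where $\rho=\nu(l;aw)$. Put $l_1=l+R$ and $l_2=l+R^4$. Covering and Lemma \ref{pack} give
\begin{align*}
\nu(l_2+R;(a+1)w)&\le\nu(l_2+2R;aw)+(2a+1)\,\nu(l_2+2R;w),\\
(a/2)^2\,\nu(l_2+2R;w)&\le\nu(l+2R^4;aw).
\end{align*}
Hence $\nu(l_2+R;(a+1)w)\le(1+O(1/a))\rho$. Put $c=\log2/(2\log B)$ and
$$
\mathcal A=\cV(l_1;aw,(k-m)w),\quad\mathcal B=\cV(l_1;\lfloor ck\rfloor w),\quad\mathcal C=\cV(l_2;(a+1)w,kw).
$$
Lemma \ref{pack} with $T=aw$ and $g=w$, and a covering by squares of side $(a+1)w$, yield
\begin{equation}\label{three}
\begin{gathered}
\log\Card\mathcal A\ge(1-O(1/a))m\rho,\qquad\log\Card\mathcal B\ge(c^2-O(1/a))m^2\rho,\\
\log\Card\mathcal C\le(1+O(1/a))m\rho .
\end{gathered}
\end{equation}

\smallskip
\emph{Step 3.} We construct an injection from $\mathcal A^m\times\mathcal B$ into $\mathcal C^{m+I}$. View an element of $\mathcal A^m$ as some $A\in\Q[z]$ of degree $<m$. Using now $G$, replace each coefficient of $\beta A$ by an element of $\cV(l_2-1;(a+1)w,kw)$ at distance at most $2^ws^{-kw}$. This gives $A^*\in\Q[z]$ of degree $<m+I$ with
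$$
|A^*(Z)|\le2^{3w-kw}.
$$
If $A_1\ne A_2$, then \eqref{liou} and Gelfond's inequality for the height of a product show that some coefficient of $\beta(A_1-A_2)$ has absolute value at least
$$
e^{-2m}B^{-(K+1)w}\,2^{-w}r^{-aw}s^{-(k-m)w}.
$$
This exceeds $2^{w+1}s^{-kw}$, because $m$ is large in terms of $a$ and $w\ge2m$. So $A\mapsto A^*$ is injective.

Cutting according to the first weight, write each $y\in\mathcal B$ as $A_y(Z)$, where $A_y$ has degree $<m$ and coefficients in $\cV(l_1+k;aw,kw)$. Send $(A,y)$ to $A^*+A_y$, whose coefficients lie in $\mathcal C$. Distinct elements of $\mathcal B$ differ by at least $B^{-ckw}=2^{-kw/2}$. Hence the value of $A^*+A_y$ at $Z$ determines $y$, and the map is injective.

With \eqref{three}, this gives $1+c^2\le1+O(1/a)$, which is false for $a$ large.
\end{proof}

We keep these values of $J$ and $k$ for the rest of the paper. We now get rid of the variables $Y_i$.

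\begin{proposition}\label{purelink}
Let $R$ be large, $\kappa=16k^2$ and $g\ge100d\log R$. Assume that $w_1,\ldots,w_g$ are good, that each $w_i/N$ is a power of $2$, and that
$$
R^9N\le w_1,\qquad\kappa w_i\le w_{i+1}\quad(i<g),\qquad\kappa w_g\le2^SN .
$$
Then the pure part of $\mathfrak S(N)$ has a link of level $R^{10}$, size $2^SN$ and gap $N$.
\end{proposition}

\begin{proof}
Let $w=w_i$. Apply Lemma \ref{reduce} with $j=\kappa$ to the link given by Proposition \ref{onelink}. Multiplication by $m(x)L(x)^\kappa$ is injective, and a rectangle with sides $2\kappa kw$ and $3kw$ is covered by $6\kappa k^2\le\kappa^2/2$ squares of side $w$. Thus, for every $l$,
$$
\nu(l;\kappa w)\le\tfrac12\kappa^2\,\nu(l+R^7;w).
$$
Using plain covering between these scales, we get
$$
\nu(l;2^SN)\le2^{-g}4^S\,\nu(l+R^8;N).
$$
Let $\nu_0$ refer to the pure part. Collecting terms according to their monomial in the $Y_i$ gives $\nu(l;N)\le(l+1)^{4d+2}\nu_0(l;N)$. Choose $l\ll R^9\log R$ with $\nu_0(l+2R^8;N)\le2\nu_0(l;N)$. If the required link did not exist, Lemma \ref{pack} would give
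$$
4^{S-1}\nu_0(l;N)\le\nu(l+2S;2^SN)\le2^{1-g}4^SR^{10(4d+2)}\nu_0(l;N).
$$
This contradicts the lower bound for $g$.
\end{proof}

\section{Derivations}

A \emph{tangent vector} of a system is an additive map $\partial$ from polynomials to $\Q$ such that $\partial(PQ)=P(x)\partial Q+Q(x)\partial P$. It is determined by its \emph{coordinates} $\partial X_i/X_i(x)$ and $\partial Y_i$, which may be chosen freely. The next lemma shows that, to first order, the relations in a long strip follow from short ones.

\begin{lemma}\label{gen}
Consider a system of height $H$, and a large constant $C_2$. Let $l,I,m,\Delta$ be positive integers with
$$
I\ge C_2R\log(Rl),\qquad\Delta\ge IlH,\qquad10\le m\le2^l .
$$
Assume that $(j\Delta,0)$ is the weight of a pure monomial of level $l$ for $0\le j\le2I^2m$. If a tangent vector $\partial$ kills all relations in $\cP(Il;I^2\Delta,I\Delta)$, then it kills all relations in $\cP(l;m\Delta,3\Delta)$.
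\end{lemma}

\begin{proof}
Put $\cP_i=\cP(4il;I^2\Delta,3i\Delta)$ and let $\nu_i$ be the corresponding value of $\nu$. By stabilization, there is $i$ with $5(i+1)\le I$ and $\nu_{i+1}\le\frac54\nu_i$. By assumption, $P(x)$ determines $\partial P$ for $P\in\cP_{i+1}$.

The values of the elements of $\cP_i$ are bounded by $e^\Delta$, and distinct values differ by at least $e^{-\Delta}r^{-I^2\Delta}s^{-I\Delta}$. Put $E=\lceil1.1I^2\rceil\Delta$. As $I$ is large, the sums $\sum_{0\le j<m}y_jr^{-jE}$ formed with such values $y_j$ are distinct. We obtain a set $\mathcal F$ of $e^{m\nu_i}$ elements of $\cP(4il+l;mE,3i\Delta)$ with distinct values.

Suppose that a relation $f\in\cP(l;m\Delta,3\Delta)$ has $\partial f\ne0$. For $P,Q\in\mathcal F$, put $W=P+Qf$. The pairs
$$
(W(x),\partial W)=(P(x),\ \partial P+Q(x)\partial f)
$$
take $e^{2m\nu_i}$ values. On the other hand, the first weights of $W$ are less than $1.2mI^2\Delta$. So $W$ is a sum of at most $1.3m$ fixed pure monomials multiplied by elements of $\cP_{i+1}$, and the values of these elements determine $(W(x),\partial W)$. Hence $2m\nu_i\le1.3m\nu_{i+1}<2m\nu_i$, which is absurd.
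\end{proof}

\begin{proposition}\label{twolinks}
Consider a pure system with at most $R$ variables, $R$ large, containing variables of weights $(\Delta,0)$ and $(0,\Delta)$. Let $M\ge2^R$ be an integer. Assume that there are

{\rm(1)} a link $(L_1,L_1')$ of level $M$, size $\Delta$ and gap at least $\Delta/M$;

{\rm(2)} a link $(L_2,L_2')$ of level $M$, size $M^6\Delta$ and gap $M^5\Delta$, involving at most $M$ monomials.

\noindent Then $\log\Delta\ll R^2\log M$.
\end{proposition}

\begin{proof}
Suppose that $\log\Delta/(R^2\log M)$ is large. By symmetry, the first link has its gap in the second coordinate. Put $\Phi=L_2-L_2'$ and let $m_1,\ldots,m_n$ be its monomials, so that $n\le M$.

\smallskip
\emph{Step 1.} Put $l_\rho=M^{3\rho+11}$. Starting with $\rho=0$, assume that we have relations $f_1,\ldots,f_\rho\in\cP(l_\rho;M^2\Delta)$ with independent differentials at $x$. Put $\vartheta_i=X_i\,\partial/\partial X_i$. Cramer's rule provides derivations $D_j=\sum_ie_{ji}\vartheta_i$ of the ring of polynomials whose values at $x$ span the tangent vectors killing $f_1,\ldots,f_\rho$. Here each $e_{ji}$ is zero or, up to sign, a $\rho\times\rho$ minor of the matrix $(\vartheta_if_t)$. So it has level $3Rl_\rho$ and weights in $[0,RM^2\Delta]^2$.

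If $D$ is a product of at most $n$ of the $D_j$, then $Dm_i=m_i\omega_{D,i}$, where $\omega_{D,i}$ has level $5RMl_\rho$ and weights in $[0,RM^3\Delta]^2$. In particular $D\Phi\in\cP(6RMl_\rho;M^7\Delta)$.

Suppose that $(D\Phi)(x)\ne0$ for some such $D$, and take a shortest one, $D=D_jD'$. Then $f=D'\Phi$ is a relation, and the value $\partial$ of $D_j$ at $x$ does not kill it. If $\partial$ does not kill $L_1-L_1'$, put $f_{\rho+1}=L_1-L_1'$. Otherwise Lemma \ref{reduce}, applied to $f$ with $j=M^8$, gives a relation in $\cP(M^2l_\rho;2M^8\Delta,3\Delta)$ which is not killed by $\partial$. Lemma \ref{gen}, with $I=M$, $l=M^2l_\rho$, $m=2M^8$ and $H=1$, then gives a relation $f_{\rho+1}\in\cP(l_{\rho+1};M^2\Delta)$ which is not killed by $\partial$. In both cases $f_1,\ldots,f_{\rho+1}$ have independent differentials at $x$.

This process stops at some $\rho\le R$. We then have $(D\Phi)(x)=0$ for all products $D$ of length at most $n$, the empty product included.

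\smallskip
\emph{Step 2.} Let $\mathcal K_t$ be the space of $c\in\Q^n$ such that $\sum_ic_i(Dm_i)(x)=0$ for all $D$ of length at most $t$. The coefficient vector of $\Phi$ lies in $\mathcal K_n$, and $\mathcal K_t=\mathcal K_{t+1}$ for some $t<n$. The space $\mathcal K_t$ is spanned by its non-zero vectors of minimal support. Since $L_2(x)\ne0$, for one of these vectors $c$ the sum of the $c_im_i(x)$ over the monomials of $L_2$ is not zero. As $c\in\mathcal K_0$, its support involves both $L_2$ and $L_2'$. After renumbering, the support is $\{1,\ldots,a\}$, with $m_1$ in $L_2$ and $m_2$ in $L_2'$.

By minimality, the matrix $(\omega_{D,i}(x))$, where $i\le a$ and $D$ has length at most $t$, has rank $a-1$. Choose $a-1$ products $D$ giving independent rows. Let $W_1,\ldots,W_a$ be the signed maximal minors of the corresponding matrix $(\omega_{D,i})$, and put $\varphi_i=W_i/m_i$. For the chosen $D$ we have identically
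$$
\sum_{i\le a}\varphi_i\,Dm_i=0,
$$
and $(\varphi_i(x))_i$ is a non-zero multiple of $c$. Apply $D_j$ to these identities and evaluate at $x$. Since $c\in\mathcal K_{t+1}$, we get $\sum_i(D_j\varphi_i)(x)(Dm_i)(x)=0$. Hence $((D_j\varphi_i)(x))_i$ is also a multiple of $c$, and $D_j(\varphi_1/\varphi_2)$ vanishes at $x$ for every $j$.

The $W_i$ and $\varphi_i$ have level $M^3l_\rho\le\Delta$. Lemma \ref{sard} gives $h(c_1/c_2)\le M^{O(R^2)}\le\Delta$. The weights of $W_i$ lie in $[0,RM^4\Delta]^2$, so $h(W_i(x))\ll RM^4\Delta$. Therefore, by \eqref{indep},
$$
M^5\Delta\ll h\Bigl(\frac{m_1(x)}{m_2(x)}\Bigr)=h\Bigl(\frac{c_2W_1(x)}{c_1W_2(x)}\Bigr)\ll RM^4\Delta .
$$
This is impossible, because $M\ge2^R$ and $R$ is large.
\end{proof}

\section{Algebraic approximation to numbers of low complexity}

We now show that only a rational approximation can be responsible for a long run of integers which are not good.

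\begin{proposition}\label{good}
Let $d$ be a large integer and let $w,j$ be integers with $w\ge\exp(d^3)$ and $2^j\ge d^{62J}$. Assume that $p(n,\xi,r)\le dn$ for $w\le n\le2^jw$, and that none of $w,2w,\ldots,2^jw$ is good. Then there is a rational number $p/q$ with
$$
1\le q\le B^{3w},\qquad|\xi-p/q|\le B^{-20\cdot2^jw}.
$$
\end{proposition}

\begin{proof}
We begin as in the proof of Gelfond's transcendence criterion. For $w'\in\{w,2w,\ldots,2^jw\}$, factor a polynomial which shows that $w'$ is not good. We get an irreducible $\Pi\in\Z[z]$ of positive degree $<J$, with coefficients bounded by $B^{3w'}$, such that $|\Pi(\xi)|\le B^{-20Jw'}$. The resultant of the factors obtained for $w'$ and $2w'$ is at most $(2J)!\,B^{9Jw'-20Jw'}<1$ in absolute value, so it vanishes. Thus $\Pi$ does not depend on $w'$, up to sign, and one of its roots $\alpha$ satisfies $|\xi-\alpha|\le B^{-20\cdot2^jw}$. We assume that $\alpha$ is irrational and derive a contradiction.

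\smallskip
\emph{Step 1.} Put $n=d^{60J}w$ and $T=4dn$. Let $u,v,p$ be given by Lemma \ref{rep}, so that
\begin{equation}\label{first}
|\alpha r^v-\alpha r^u-p|\le2r^{-n}.
\end{equation}
Let $S$ be minimal with $2^Sw\ge2T$; thus $S\ll\log d$. Apply Lemma \ref{sparse} with $b=r$ and $N=w$. Form a system with variables $Y_i$ for the values of the $A_t$ and for the coefficients of $\Pi$, variables of weight $(\sigma,0)$ for $\sigma\in\Sigma\cup\{2^iw:0\le i\le2S\}$, and two variables $X',X''$ of weights $(-v,0)$, $(-u,0)$. All second weights are zero, and we ignore them. The system has $O(d^2)$ variables and height $O(d^2w)$. The truncated series is a polynomial $F$ of level $O(S)$, with weights in $[0,4T]$, such that $|F(x)-\alpha|\le r^{-T}$. We shall add variables $Y_i$ a bounded number of times, and their number will remain $O(d^2)$.

Call a triple $(\gamma',\gamma'',P)$ \emph{admissible}, for a system of height $H$, if the following conditions hold.
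\begin{itemize}
\item The numbers $\gamma',\gamma''$ lie in $\Q(\alpha)$, and their coordinates in the basis $1,\alpha,\alpha^2,\ldots$ are values of variables $Y_i$.
\item $P$ is a polynomial of level $O(S)$ with weights in $[-v,0]$.
\item $|\gamma'r^v+\gamma''r^u-P(x)|\le e^Hr^{-n}$.
\end{itemize}
By \eqref{liou}, the integer $p$ differs by a rational number of height $O(Sd^2w)$ from the value of the part of $(X'-X'')F$ of weight $\le0$. After adding $O(1)$ variables, we thus have an admissible triple $(\alpha,-\alpha,P_1)$ with $P_1(x)=p$, for a system of height $d^{20}w$.

\smallskip
\emph{Step 2.} Assume that we have a system of height $H=d^{20a}w$ and admissible triples $(\gamma_i',\gamma_i'',P_i)$, $1\le i\le a$, beginning with the one above, such that the pairs $(\gamma_i',\gamma_i'')$ are linearly independent over $\Q$. Note that $a<2J$. We show how to differentiate these triples.

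Replacing $\alpha$ by $F$, and rational coefficients by the corresponding variables, define
$$
E_0=\Pi(F),\qquad E_i=\gamma_i'(F)X'+\gamma_i''(F)X''-P_i\quad(1\le i\le a).
$$
These polynomials have level $O(S)$ and weights in $[-T,4JT]$. We have $|E_i(x)|\le e^{O(H)}r^{-t_i}$, where $t_0=T$ and $t_i=n$ for $i\ge1$. By \eqref{liou}, the part of $E_i$ of weight $<t_i$ has the value $y_ir^{-t_i}$ with $h(y_i)\ll SH$. Add variables with the values $y_i$. The system now has height $dH$, and
\begin{equation}\label{split}
E_i=f_i+E_i',
\end{equation}
where $f_i$ is a relation, all weights of $E_i'$ are at least $t_i$, and both have level $O(S)$ and weights in $[-T,4JT]$.

Put $\Delta=d^5H$, and let $\mathcal T$ be the space of tangent vectors killing all relations in $\cP(d^4;d^6\Delta,d^3\Delta)$. We may apply Lemma \ref{gen} with $l=d$, $I=d^3$ and $m=d^{62J}$, because every non-negative multiple of $w$ up to $2^{2S}w\ge d^{120J}w$ is the weight of a pure monomial of level $2S+1$. After multiplying the $f_i$ by such a monomial of weight $T$, we find that every $\partial\in\mathcal T$ kills them.

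The linear equations defining $\mathcal T$ have coefficients of height $O(d^{11}H)$. Put $H'=d^{17}H$. By Cramer's rule, $\mathcal T$ has a basis such that the heights of the coordinates of each member add up to $O(H')$. Let $\partial$ belong to this basis. By \eqref{split},
\begin{equation}\label{dE}
|\partial E_i|\le e^{O(H')}r^{-t_i}\qquad(0\le i\le a).
\end{equation}
Let $\Pi^\partial$ be obtained by applying $\partial$ to the coefficients of $\Pi$, viewed as variables, and put $\partial\alpha=-\Pi^\partial(\alpha)/\Pi'(\alpha)$. The Leibniz rule then defines $\partial\gamma_i'$ and $\partial\gamma_i''$ in $\Q(\alpha)$. Set
$$
\delta_i'=\partial\gamma_i'+\gamma_i'r^{-v}\partial X',\qquad\delta_i''=\partial\gamma_i''+\gamma_i''r^{-u}\partial X''.
$$
Since $|\Pi'(\alpha)|\ge e^{-O(w)}$, the case $i=0$ of \eqref{dE} gives $|\partial F-\partial\alpha|\le e^{O(H')}r^{-T}$. As $T-v\ge n$, the other cases give
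\begin{equation}\label{newtriple}
|\delta_i'r^v+\delta_i''r^u-\partial P_i|\le e^{O(H')}r^{-n}.
\end{equation}
Fix $i$, and add variables for the coordinates of $\partial$, $\delta_i'$ and $\delta_i''$. By the chain rule, $\partial P_i$ becomes the value of a polynomial of level $O(S)$ with weights in $[-v,0]$. So \eqref{newtriple} provides an admissible triple for a system of height $d^{20}H$.

If, for some $\partial$ in the basis and some $i$, the pair $(\delta_i',\delta_i'')$ is outside the span of the previous pairs, we repeat this step with $a+1$ triples. This can happen only fewer than $2J$ times.

\smallskip
\emph{Step 3.} We therefore reach a stage at which, for each $\partial$ in the basis of $\mathcal T$,
$$
(\delta_i',\delta_i'')=\sum_{t\le a}\lambda_{it}(\gamma_t',\gamma_t'')\qquad(1\le i\le a),
$$
with rational numbers $\lambda_{it}$ of height $O(H')$. The rational number $\partial P_i-\sum_t\lambda_{it}P_t(x)$ has denominator at most $e^{O(H')}$. By \eqref{newtriple}, its absolute value is at most $e^{O(H')}r^{-n}$. Since $H'\le d^{40J}w$, it is zero.

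Introduce a further variable $Y_\sigma$ for each conjugate $\sigma(\alpha)$, and extend $x$ by $Y_\sigma=\sigma(\alpha)$. Take a maximal family, with independent differentials, of the relations defining $\mathcal T$, together with the polynomials $\Pi(Y_\sigma)$. All these have level $d^4$ and independent differentials. The common kernel of these differentials is spanned by our vectors $\partial$, extended by $\partial Y_\sigma=\sigma(\partial\alpha)$.

Consider the matrix whose $i$-th row consists of all the $\gamma_i'(Y_\sigma)X'$ and $\gamma_i''(Y_\sigma)X''$. It has rank $a$ at $x$, since the pairs $(\gamma_i',\gamma_i'')$ are independent over $\Q$. Let $\Gamma$ be an $a\times a$ submatrix which is invertible at $x$, and let $\mathbf P$ be the column of the $P_i$. With $\Lambda=(\lambda_{it})$, we have shown that $\partial\Gamma=\Lambda\Gamma(x)$ and $\partial\mathbf P=\Lambda\mathbf P(x)$. Hence $\partial(\Gamma^{-1}\mathbf P)=0$. By Lemma \ref{sard}, the entries of $\Gamma(x)^{-1}\mathbf P(x)$ have height at most $d^{O(d^2)}\le w$.

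The first row now gives $p=c'r^v+c''r^u$, where $c',c''$ have height $O(w)$ and lie in the splitting field of $\Pi$. Taking normalized traces, we may suppose that they are rational. As $v-u\ge n$, \eqref{first} gives $|\alpha-c'|\le e^{O(w)}r^{-n}$. This contradicts Liouville's inequality $|\alpha-c'|\ge e^{-O(w)}$.
\end{proof}

\section{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{finite}]
Here the constants may also depend on $\eta$ and $\theta$. Let $N$ be large and suppose that (1) and (2) both fail. Put
\begin{gather*}
d=\lceil(2\log N)^\eta\rceil,\qquad j=\lceil2(\log N)^\theta\rceil,\qquad g=\lceil d(\log d)^2\rceil,\\
S=3(g+1)j,\quad R=C_1dS,\quad M=R^{11R},\quad\Delta=2^SN,\quad N'=M^5\Delta .
\end{gather*}
Then $R\ll(\log N)^{2\eta+\theta}(\log\log N)^2$. Since $2\eta+\theta<1/3$, we have
\begin{equation}\label{budget}
R^3\log R=o(\log N)\qquad\text{and}\qquad2^{S+2}N'\le N\exp((\log N)^{1/3}).
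\end{equation}
In particular, \eqref{hyp} holds for both $N$ and $N'$.

Let $N_*\in\{N,N'\}$ and $1\le i\le g$. The size conditions of Proposition \ref{good} are satisfied by $w=2^{3ij}N_*$, and its conclusion would imply (2). Hence one of $w,2w,\ldots,2^jw$ is good; call it $w_i$. The integers $w_1,\ldots,w_g$ satisfy the hypotheses of Proposition \ref{purelink}. So the pure part of $\mathfrak S(N_*)$ has a link of level $R^{10}$, size $2^SN_*$ and gap $N_*$. This link involves at most $(2R^{10}+1)^R\le M$ monomials.

The union of the two pure systems has at most $2R$ variables, and $2^S\le2^{2R}\le M$. Proposition \ref{twolinks} applies and gives
$$
\log N\le\log\Delta\ll R^2\log M\ll R^3\log R,
$$
which contradicts \eqref{budget}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $\eta'$ with $\max(0,\eta)<\eta'<1/6$, and $\theta>0$ with $2\eta'+\theta<1/3$. There are $c,\mu>0$ such that $|\xi-p/q|\ge cq^{-\mu}$ for all rational numbers $p/q$ with $q\ge 1$. So alternative (2) of Theorem \ref{finite} fails for all large $N$, and (1) holds with the exponent $\eta'$.
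\end{proof}

\begin{proof}[Proof of Theorem \ref{all}]
We use the Subspace Theorem in the following form \cite[Section 7.2]{BG}. Let $\mathcal S$ be a finite set of places of $\Q$ containing $\infty$, and let $\eps>0$. For $v\in\mathcal S$, let $\ell_{1v},\ldots,\ell_{Dv}$ be independent linear forms on $\Q^D$. Then the non-zero vectors $y$ of $\mathcal S$-integers with
$$
\prod_{v\in\mathcal S}\prod_{i\le D}|\ell_{iv}(y)|_v\le\Bigl(\prod_{v\in\mathcal S}\max_i|y_i|_v\Bigr)^{-\eps}
$$
lie in finitely many proper subspaces. We take for $\mathcal S$ the infinite place and the primes dividing $rs$.

Suppose that $p(n,\xi,r)+p(n,\xi,s)\le dn$ for all $n$, with $d$ large. Letting $j$ tend to infinity in Proposition \ref{good}, we see that infinitely many powers $w$ of $2$ are good, since $\xi$ is irrational. Fix $S$ large in terms of $d$; the implied constants below do not depend on $S$. Put $R=C_1dS$ and $N=2^{-S}kw$. By Proposition \ref{onelink}, for each large such $w$ the system $\mathfrak S(N)$ has a link $(L,L')$ of level $R^6$, size $kw$ and gap $w$.

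Passing to a subsequence, we may assume that the variables and the polynomials $L,L'$ do not depend on $w$, that the gap is in the second coordinate (say), and that all weights divided by $w$ converge. By a diagonal argument, we may also assume that each polynomial vanishes at $x$ either for all large $w$ or for only finitely many $w$. The polynomials of the first kind generate a prime ideal of $\Q[X^{\pm1},Y]$. We work in the quotient ring, where $L=L'\ne0$.

Let $\mathcal E_l$ be the span of the monomials of level $l$ with limit weight in $[0,\frac12)^2$. As $1\le\dim\mathcal E_l\le(3l)^R$, there is $l\ll R^8\log R$ with $\dim\mathcal E_{l+R^7}\le2\dim\mathcal E_l$. Let $\mathcal U$ be the span of the monomials of level $l+R^6$ with limit weight in $[0,k+1)^2$. By covering, $D=\dim\mathcal U\ll\dim\mathcal E_l$.

Let $\mathcal U_{\le\tau}$ and $\mathcal U_{>\tau}$ be spanned by those of these monomials whose second limit weight is $\le\tau$ and $>\tau$, respectively. For $\tau$ in an interval of length $\frac12$, both spaces contain $L\mathcal E_l=L'\mathcal E_l$, which has dimension $\gg D$. Choose monomial bases $\mathcal B^-$ and $\mathcal B^+$ of $\mathcal U$ greedily, by increasing and by decreasing second limit weight. The second limit weight of the quotient $\Omega=\prod_{m\in\mathcal B^+}m\big/\prod_{m\in\mathcal B^-}m$ is
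$$
\int\bigl(\dim\mathcal U_{\le\tau}+\dim\mathcal U_{>\tau}-D\bigr)\,d\tau=\int\dim(\mathcal U_{\le\tau}\cap\mathcal U_{>\tau})\,d\tau\gg D .
$$
The variables $Y_i$ contribute at most $R^9H\ll R^{11}2^{-S}w$ to the height of each $m(x)$. Since $S$ is large, \eqref{indep} provides a constant $c>0$, independent of $S$, and a place $v_0\in\mathcal S$ with $|\Omega(x)|_{v_0}\le e^{-cDw}$ for infinitely many $w$.

With $q$ as in \eqref{liou}, the vector $y=(q^{R^9}m(x))_{m\in\mathcal B^-}$ has $\mathcal S$-integer coordinates, and $\prod_{v\in\mathcal S}\max_i|y_i|_v\le e^{O(w)}$. At $v_0$ take the linear forms expressing $\mathcal B^+$ in terms of $\mathcal B^-$, and at the other places take the coordinates. By the product formula, the double product is at most
$$
e^{2R^9HD}|\Omega(x)|_{v_0}\le e^{-cDw/2}.
$$
By the Subspace Theorem, a non-trivial linear combination of the elements of $\mathcal B^-$ vanishes at $x$ for infinitely many $w$. It is then zero in the quotient ring, although $\mathcal B^-$ is a basis. This contradiction completes the proof.
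\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} B. Adamczewski and Y. Bugeaud, \emph{On the complexity of algebraic numbers I. Expansions in integer bases}, Ann. of Math. 165 (2007), 547--565.

\bibitem{AF} B. Adamczewski and C. Faverjon, \emph{Mahler's method in several variables and finite automata}, arXiv:2012.08283.

\bibitem{AMZ} F. Amoroso, D. Masser and U. Zannier, \emph{Bounded height in pencils of finitely generated subgroups}, Duke Math. J. 166 (2017), 2599--2642.

\bibitem{BG} E. Bombieri and W. Gubler, \emph{Heights in Diophantine Geometry}, Cambridge University Press, 2006.

\bibitem{BM} W. D. Brownawell and D. W. Masser, \emph{Vanishing sums in function fields}, Math. Proc. Cambridge Philos. Soc. 100 (1986), 427--434.

\bibitem{Bu} Y. Bugeaud, \emph{On the expansions of a real number to several integer bases}, Rev. Mat. Iberoam. 28 (2012), 931--946.

\bibitem{BE} Y. Bugeaud and J.-H. Evertse, \emph{On two notions of complexity of algebraic numbers}, Acta Arith. 133 (2008), 221--250.

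\bibitem{BK} Y. Bugeaud and D. H. Kim, \emph{On the expansions of real numbers in two integer bases}, Ann. Inst. Fourier 67 (2017), 2225--2235.

\bibitem{CZ} P. Corvaja and U. Zannier, \emph{A subspace theorem approach to integral points on curves}, C. R. Math. Acad. Sci. Paris 334 (2002), 267--271.

\bibitem{Fu} H. Furstenberg, \emph{Intersections of Cantor sets and transversality of semigroups}, in: Problems in Analysis, Princeton University Press, 1970, 41--59.

\bibitem{Ho} M. Hochman, \emph{Dense $\times b$-orbits from $\times a$-invariant sets and measures, in zero entropy}, arXiv:2609.21481.

\bibitem{KNP} T. Kociumaka, G. Navarro and N. Prezza, \emph{Towards a definitive compressibility measure for repetitive sequences}, arXiv:1910.02151.

\bibitem{Ko} E. R. Kolchin, \emph{Rational approximation to solutions of algebraic differential equations}, Proc. Amer. Math. Soc. 10 (1959), 238--244.

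\bibitem{KPS} T. Krick, L. M. Pardo and M. Sombra, \emph{Sharp estimates for the arithmetic Nullstellensatz}, Duke Math. J. 109 (2001), 521--598.

\bibitem{MH} M. Morse and G. A. Hedlund, \emph{Symbolic dynamics}, Amer. J. Math. 60 (1938), 815--866.

\bibitem{RV} M. Ru and P. Vojta, \emph{Schmidt's subspace theorem with moving targets}, Invent. Math. 127 (1997), 51--65.

\bibitem{Sh} P. Shmerkin, \emph{On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions}, Ann. of Math. 189 (2019), 319--391.

\bibitem{St} R. Stephan, \emph{The Evertse--Ferretti interval result for a set of weights, and the exponent $1/2$ in three complexity bounds}, arXiv:2611.16536.

\bibitem{Wu} M. Wu, \emph{A proof of Furstenberg's conjecture on the intersections of $\times p$- and $\times q$-invariant sets}, Ann. of Math. 189 (2019), 707--751.

\end{thebibliography}

\end{document}
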